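\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{fact}{Fact}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\sd}{\mathbin{\triangle}}
\newcommand*{\mass}[1]{\|#1\|}

\title{Weighted matroid matching without a representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a matroid whose ground set is partitioned into $n$ pairs, called \emph{lines}. A set of lines is a \emph{matroid matching} when its union is independent. Iwata and Kobayashi showed that a maximum weight matroid matching can be found in polynomial time when $M$ is given by a matrix over a field. For a general matroid given by an independence oracle, exponentially many oracle calls are needed.

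In this paper we show that the mere existence of a representation removes the exponential barrier. If $M$ is representable over some field or skew field, then a deterministic local search finds a maximum weight matroid matching of every size in $n^{O(\log n)}$ steps, using nothing but the independence oracle. The hypothesis cannot be made local: for every $c$, the problem remains exponential for matroids all of whose minors with at most $c$ elements are representable.
\end{abstract}

\section{Introduction}
Let $M$ be a matroid on the set $E$, let $L$ be a partition of $E$ into $n$ pairs, called \emph{lines}, and let $w:L\to\Q$ be a weight function. A set of lines is a \emph{matroid matching} if its union is independent in $M$. The \emph{weighted matroid matching problem}, or weighted matroid parity problem, asks for a matroid matching of maximum weight. It goes back to Lawler \cite{Lawler}, and it contains weighted matching in graphs as well as weighted matroid intersection.

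If $M$ is an arbitrary matroid given by an independence oracle, then already the unweighted problem takes exponentially many oracle calls \cite{JensenKorte,Lovasz}. Lov\'asz \cite{Lovasz} solved the unweighted problem for matroids given by a matrix. The weighted problem for matrices remained open for more than thirty years, until it was solved by Iwata and Kobayashi \cite{IK}; another solution was announced by Pap \cite{Pap}. These algorithms compute with the representation, and they construct vectors that are not elements of $M$.

Work on the weighted problem without a matrix has concentrated on relaxations and approximations. Gijswijt and Pap \cite{GP} optimize arbitrary weights over the fractional matroid matching polytope of Vande Vate \cite{VandeVate}, in any matroid. Lee, Sviridenko and Vondr\'ak \cite{LSV} gave an approximation scheme for the unweighted problem, and Soto \cite{Soto} gave one for the weighted problem in strongly base orderable matroids; see \cite{Hirai} for a recent discussion. This leaves open what it is that makes weighted matroid matching tractable: the access to a matrix, or a combinatorial property that linear matroids have.

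In the present paper we show that, up to a logarithm in the exponent, it is the latter.

\begin{theorem}\label{main}
Let $M$ be given by an independence oracle, and suppose that $M$ is representable over some skew field. Then a deterministic algorithm finds, for every $k$ for which one exists, a maximum weight matroid matching of size $k$, using $n^{O(\log n)}$ oracle calls and arithmetic operations.
\end{theorem}

The algorithm is told neither the representation nor the skew field. To our knowledge, no exact algorithm with a subexponential number of oracle calls was known for the weighted problem, even for matroids representable over $\Q$. The theorem does not follow by first recovering a matrix, since that takes exponentially many calls (see Section~\ref{prelim}).

The algorithm keeps a table of sets of lines that become independent when $O(\log n)$ elements are removed, and it tries to improve the table by adding or deleting one line. The representation occurs only in the analysis. There we run the primal-dual method of Edmonds \cite{Edmonds} on the support graph of a matrix, and modify the matrix on the way to prevent cancellation. This is the idea of combinatorial relaxation, due to Murota \cite{Murota}, and the auxiliary row and column that we attach to a blossom are adapted from \cite{IK}. The main new step is to show that the resulting nested blossoms, which the oracle cannot see, can be traversed through optimal solutions with only logarithmically many removed elements.

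We also show that the bound of Theorem~\ref{main} fails if only the small minors of $M$ are assumed to be representable (Theorem~\ref{local}). We have not obtained a polynomial bound, and our proof does not cover algebraic matroids.

\section{Preliminaries}\label{prelim}
We refer to \cite{Oxley} for matroid terminology. Logarithms are to base $2$. For $P\subseteq L$, we denote by $E(P)$ the union of the lines in $P$.

Let $X\subseteq E$. We call $P\subseteq L$ a \emph{matroid matching up to $X$} if $X\subseteq E(P)$ and $E(P)\setminus X$ is independent. We call $P$ \emph{$h$-extreme} if, for some $X$ with $|X|\leq h$, it is the heaviest matroid matching up to $X$ of size $|P|$. So the $0$-extreme sets are the solutions we are looking for. The combinatorial property behind Theorem~\ref{main} is the following.

\begin{theorem}\label{connect}
Let $M$ be representable over a skew field, let the weights be real numbers that are linearly independent over $\Q$, and let
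\begin{equation}\label{defh}
h:=\lfloor 5\log (2n+2)\rfloor+6 .
\end{equation}
Suppose that there is a matroid matching of size $k+1$. Then the heaviest matroid matchings of sizes $k$ and $k+1$ are joined by a sequence of $h$-extreme sets in which consecutive sets differ in at most one line.
\end{theorem}

The theorem is proved in Section~\ref{correct}. For that purpose we fix $k$, and translate matroid matchings into matchings of a graph.

Add two coloops $u$ and $v$ to $M$, and truncate to rank $2k+2$. The resulting matroid $M'$ on $E':=E\cup\{u,v\}$ is again representable over a skew field.\footnote{Multiply the representing matrix on the left by a matrix with $2k+2$ rows whose entries are central indeterminates. Any set of at most $2k+2$ independent columns stays independent. Indeed, it does so under a suitable $0$--$1$ substitution, and a dependency would survive the substitutions $t\mapsto a$, made one at a time after clearing denominators and cancelling factors $t-a$.}

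Let $A$ be a matrix over this skew field, with $E'$ among its columns. We call the columns in $E'$ \emph{real}. The other columns and all the rows are called \emph{virtual}. For $I\subseteq E'$, let $A[I]$ be obtained from $A$ by deleting the columns in $E'\setminus I$. We call $A$ a \emph{model} if
\begin{equation}
\text{$A[I]$ is square and invertible if and only if $I$ is a base of $M'$.}
\end{equation}
A representation of $M'$ with $2k+2$ rows is a model.

The \emph{graph} $G$ of a model has the rows and columns as its vertices. It has an \emph{entry edge} of cost $0$ for every nonzero entry of $A$. It also has, for every line $l$, a \emph{line edge} of cost $w_l$ joining the two elements of $l$. Costs are denoted by $c$.

Let $J$ be a matching in $G$ that covers all virtual vertices. We denote by $X(J)$ the set of uncovered vertices, called the \emph{holes} of $J$, and by $P(J)$ the set of lines whose edge is \emph{not} in $J$. Thus $c(J)=w(L)-w(P(J))$, and the real vertices that $J$ covers by entry edges form the set
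\begin{equation}
I(J):=\big(E(P(J))\cup\{u,v\}\big)\setminus X(J).
\end{equation}

\begin{fact}
\begin{itemize}
\item[(i)] Let $P\subseteq L$ and $X\subseteq E(P)\cup\{u,v\}$. If $(E(P)\cup\{u,v\})\setminus X$ is a base of $M'$, then there is a matching $J$ covering all virtual vertices with $P(J)=P$ and $X(J)=X$.
\item[(ii)] Let $J$ be a matching covering all virtual vertices. If no other matching has the same uncovered vertices and the same line edges, then $I(J)$ is a base of $M'$.
\end{itemize}
\end{fact}
\begin{proof}
The support of an invertible matrix has a perfect matching, by Hall's theorem. A matrix whose support has a unique perfect matching can be permuted to triangular form with nonzero diagonal, and hence is invertible.
\end{proof}

Since $M$ has matroid matchings of sizes $k$ and $k+1$, part (i) shows that in every model both $G$ and $G-u-v$ have a perfect matching.

\subsection*{Oracles and technical remarks}
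The oracle takes a subset of $E$ and reports whether it is independent. It does not allow us to compute a representation efficiently. For example, the free spike with $n$ legs, and the $2^n$ spikes obtained from it by making one transversal dependent, are all representable over $\Q$. Recognizing the free one takes $2^n$ calls.

The algorithm uses the weights only to compare sets of lines. We number the lines $l_1,\ldots,l_n$, and break ties between sets $P$ of equal weight by $\sum_{l_i\in P}2^i$. The resulting linear order is induced by a small perturbation of $w$ whose values are linearly independent over $\Q$. In the analysis we therefore assume that $w$ itself has this property.

\section{A matrix operation}\label{operation}
Let $A$ be a model. Let $\cB$ be a laminar family of vertex sets of $G$ that contains all singletons. Its members are called \emph{nodes}, its maximal members \emph{top nodes}, and its non-singleton members \emph{blossoms}. The \emph{children} of a blossom are the maximal nodes properly contained in it. An edge \emph{leaves} a node if exactly one of its ends is in the node. A vertex $x$ of a node $B$ is a \emph{port} of $B$ if some entry edge at $x$ leaves $B$.

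For $y\in\R^{\cB}$ we write $p(x):=\sum_{B\ni x}y_B$. The \emph{slack} of an edge $e=xx'$ is
\begin{equation}\label{slack}
c(e)-\sum_{B:\ e\text{ leaves }B}y_B\;=\;c(e)-p(x)-p(x')+2\sum_{B\ni x,x'}y_B ,
\end{equation}
and $e$ is \emph{tight} if its slack is $0$. We call $(A,\cB,y)$ a \emph{frame} if all slacks are nonnegative, and every blossom $B$ satisfies $y_B\geq 0$ and the following two conditions.
\begin{itemize}
\item[(B1)] The children of $B$, with all tight edges between different children, form an odd cycle of length at least $3$. We call these edges the \emph{cycle edges} of $B$.
\item[(B2)] No two distinct ports of $B$ are joined by a path of even length in $G$ whose edges are both entry edges and cycle edges of $B$.
\end{itemize}

By (B1), every node has odd size. Since the entry edges form a bipartite graph, every blossom contains a line edge.

For a node $B$ and $x\in B$, we define a perfect matching $J(B,x)$ of $B-x$ recursively. Pair off the children not containing $x$ by cycle edges. In each child $N$ take $J(N,z)$, where $z$ is either $x$ or the end in $N$ of the chosen cycle edge. The edges of $J(B,x)$ are tight. Exactly one of them leaves each node $B'\subseteq B$ with $x\notin B'$, and none leaves a node containing $x$. Writing $Y(N):=\sum_{B\subseteq N}y_B$, we get
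\begin{equation}\label{costJ}
c(J(N,x))=Y(N)-p(x)\quad\text{for every top node $N$ and $x\in N$.}
\end{equation}

Condition (B2) serves to exclude cancellation. We call a matching \emph{lean on $B$} if its edges inside $B$ are tight and at most one of its edges leaves each node $B'\subseteq B$.

\begin{lemma}\label{unique}
Let $J$ and $J'$ be lean on a node $B$ of a frame. Suppose that they cover the same vertices of $B$, and have the same line edges meeting $B$. Then they have the same edges inside $B$. In particular, if $x\neq x'$ are ports of $B$, then $J(B,x)$ and $J(B,x')$ do not have the same line edges.
\end{lemma}
\begin{proof}
We may assume that $B$ is a blossom and, by induction, that $J$ and $J'$ agree inside each child. Let $Z$ be the set of edges of $J\sd J'$ that meet $B$. These are entry edges, those inside $B$ are cycle edges, and every vertex of $B$ has degree $0$ or $2$ in $Z$.

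Suppose that $Z$ has an edge inside $B$. By (B1), the cycle edges contain no even cycle of $G$. So the given edge lies on a maximal path of cycle edges in $Z$, and at both ends of this path an edge of $Z$ leaves $B$. As $J$ and $J'$ are lean, one of these two edges is in $J$ and the other is in $J'$. Hence the path has even length, contradicting (B2).

For the last statement, extend $J(B,x)$ and $J(B,x')$ by entry edges leaving $B$ at $x$ and at $x'$, respectively.
\end{proof}

The following changes to $A$ give another model.
\begin{itemize}
\item Adding a left multiple of a row to another row, or a right multiple of a virtual column to another column.
\item Adding or removing a row and a virtual column that meet in a nonzero entry, provided that this is the only nonzero entry of the row or of the column.
\end{itemize}

Let $x$ be a row, and let $Z$ be a set of neighbours of $x$ outside the top node containing $x$. Add a virtual column $b$ and a row $t$. The row $t$ agrees with $x$ on $Z$, has a $1$ in column $b$, and is zero elsewhere, and the column $b$ has no other nonzero entry. Now subtract $t$ from $x$. In $G$, this replaces the edges $xz$ ($z\in Z$) by edges $tz$, and adds the edges $xb$ and $bt$. We make $\{t\}$ and $\{b\}$ top nodes, with
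\begin{equation}
y_{\{t\}}:=p(x),\qquad y_{\{b\}}:=-p(x).
\end{equation}
Then $xb$ and $bt$ are tight, and $tz$ has the slack that $xz$ had. We call this operation \emph{splitting $x$ along $Z$}. A column, real or virtual, is split along a set of adjacent rows in the same way.

A \emph{position} is a frame together with a set $F$ of tight edges between top nodes, at most one at each top node. The top nodes not met by $F$ are \emph{exposed}, and each other top node has a \emph{partner} at the other end of its edge in $F$. A position is \emph{strict} if $y_B>0$ for all blossoms, and the edges in $F$ are the only tight edges between top nodes.

An entry edge in $F$ is \emph{sealed at} its end $x$ if no other entry edge at $x$ leaves the top node containing $x$. A position is \emph{clean} if it is strict and every entry edge in $F$ is sealed at one of its ends.

\begin{lemma}\label{perturb}
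Consider a position in which the top nodes, with the tight edges between them, form a forest. Then an arbitrarily small change of $y$ on the top nodes keeps the edges of $F$ tight, and gives all other edges between top nodes positive slack. The value of $y$ on one prescribed top node can be kept fixed.
\end{lemma}
\begin{proof}
Contract the edges of $F$ in the forest and root each component, using the prescribed node as a root. Suppose that an edge leads from depth $d-1$ to depth $d$, where it ends in the top node $N$. Lower $y_N$ by $2^d\epsilon$, and raise the value of the partner of $N$, if there is one, by the same amount. For small $\epsilon>0$ this has the required effect.
\end{proof}

\begin{lemma}\label{seal}
Every strict position can be turned into a clean position with the same blossoms and the same exposed nodes. The sum of $y$ over the nodes contained in non-exposed top nodes, and the value of $y$ on each exposed node, change arbitrarily little.
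\end{lemma}
\begin{proof}
Let $xx'\in F$ be an entry edge that is not sealed, where $x$ is a row. Split $x$ along all its neighbours outside its top node, creating $t$ and $b$. Then split $x'$ along all adjacent rows outside its top node, creating $t'$ and $b'$. Now $t$ is a row, $t'$ is a virtual column, and $tt'$ is tight. Use row $t$ to clear the rest of column $t'$, and remove $t$ and $t'$. In $F$, replace $xx'$ by $xb$ and $x'b'$, which are sealed at $x$ and at $x'$. Note that $y_{\{b\}}+y_{\{b'\}}=0$.

The clearing changes only entries $(z,z')$ for which $zt'$ and $tz'$ were edges. By (\ref{slack}) and $p(t)+p(t')=0$, the slack of $zz'$ is at least the sum of the slacks of $zt'$ and $tz'$. Since the position was strict, this sum is positive unless $(z,z')=(b',b)$. So the clearing destroys no tight edge, and it creates only the tight edge $bb'$.

Apart from $b$ and $b'$, every such $z$ or $z'$ already had an entry edge outside $F$ leaving its top node. Hence no blossom gets a new port, and sealed edges stay sealed. So we again have a position. Lemma~\ref{perturb} makes it strict, and it has fewer unsealed edges than before. We repeat.
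\end{proof}

\section{Algorithm for maximum weight matroid matching}
Let $h$ be as in (\ref{defh}). The algorithm keeps a table with one cell for each pair $(j,X)$, where $0\leq j\leq n$, $X\subseteq E$ and $|X|\leq h$. The cell $(j,X)$ is empty, or holds a matroid matching up to $X$ of size $j$. The number of cells is at most
\begin{equation}
K:=(n+1)(2n+1)^h=n^{O(\log n)}.
\end{equation}

Initially, the cell $(0,\emptyset)$ holds the empty set of lines and all other cells are empty. The algorithm then performs the following iteration $K$ times.

\medskip
\textbf{Iteration.} Consider every set $P$ that is in the table at the start of the iteration, every $P'\subseteq L$ with $|P\sd P'|\leq 1$, and every $X\subseteq E(P')$ with $|X|\leq h$. Ask the oracle whether $E(P')\setminus X$ is independent. If so, store $P'$ in the cell $(|P'|,X)$, unless that cell holds a heavier set.
\medskip

The output consists of the contents of the cells $(k,\emptyset)$.

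\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{connect}]
Once an $h$-extreme set has occurred as $P'$, it is stored in a cell for which it is the heaviest possible set, and it is never removed from that cell. There are at most $K$ such sets, as each cell accounts for at most one.

By Theorem~\ref{connect}, the heaviest matroid matching of size $k$ is joined to the empty set by a sequence of $h$-extreme sets, with consecutive sets differing in at most one line. A shortest such sequence has at most $K$ terms, and each iteration reaches at least one further term. So the output is correct. The algorithm makes at most $K^3$ oracle calls, with polynomially many further operations for each of them.
\end{proof}

\section{Correctness of the algorithm}\label{correct}
In this section we prove Theorem~\ref{connect}. We first construct a frame in which the optimal solutions of sizes $k$ and $k+1$ are both tight. We then pass from one to the other along tight edges, using few holes.

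\subsection*{Constructing a frame}

\begin{proposition}\label{frame}
There is a position with the following properties.
\begin{itemize}
\item Every blossom $B$ has $y_B>0$.
\item The top nodes, with the tight edges between them, form a forest.
\item The exposed nodes are $\{v\}$ and a node containing $u$, and they are joined by an $F$-alternating path in this forest.
\end{itemize}
\end{proposition}
\begin{proof}
Start with any model, no blossoms, $F=\emptyset$, and $y$ so negative that all slacks are positive. This position is clean.

Below we describe a \emph{search}. It starts from a clean position and an exposed node, the \emph{root}, which may grow into a larger blossom during the search. It ends in a position that has the first two properties, and an $F$-alternating path of tight edges from the root to another exposed node. The exposed nodes other than the root stay as they are.

In a first stage we disregard the slacks of the edges at $u$ and $v$, treating them as infinite. While there is an exposed node other than $\{u\}$ and $\{v\}$, we search from it, augment $F$ along the path found, and restore a clean position by Lemmas~\ref{perturb} and \ref{seal}. We then choose $y_{\{u\}}$ and $y_{\{v\}}$ so negative that the edges at $u$ and $v$ have positive slack. One more search, from $\{u\}$, gives the proposition.

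A search consists of \emph{rounds}. A round starts from a clean position and grows an alternating tree of top nodes from the root. Nodes at even depth are \emph{outer} and nodes at odd depth are \emph{inner}. Every inner node has exactly two tree edges, the lower of which is in $F$. As long as the round continues, the tight edges between top nodes are those of the tree and of $F$, and all blossoms have positive value.

We raise $y$ on the outer nodes and lower it on the inner nodes, at the same rate, until at least one of the following happens.
\begin{itemize}
\item[(a)] An edge from an outer node to a top node outside the tree becomes tight.
\item[(b)] An inner blossom gets value $0$.
\item[(c)] An edge between two outer nodes becomes tight.
\end{itemize}
One of these must occur. Otherwise the inner nodes are singletons and the outer nodes have no other neighbours, except possibly $u$ and $v$ in the first stage. The outer nodes are odd and outnumber the inner nodes, so this contradicts the existence of perfect matchings in $G-u-v$ and in $G$.

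We need to know which events can occur together. Let $W$ be the union of the root and the non-exposed top nodes, and let $Y:=\sum_{B\subseteq W}y_B$. The above change of $y$ increases $Y$. For a vertex $x$ in an outer node, switch $F$ along the tree path from the root to that node, and complete it inside the top nodes by matchings $J(N,\cdot)$. This gives a perfect matching $J_x$ of $W-x$, with $c(J_x)=Y-p(x)$.

Using (\ref{costJ}), we obtain an equation for each kind of event. In (a), for a tight edge $e=xz$ with $x$ outer and $z$ in the top node $N$ outside the tree,
\begin{equation}\label{eventa}
Y+Y(N)=c(J_x)+c(e)+c(J(N,z)).
\end{equation}
In (b), let $B$ be the blossom, let $f=xz$ with $z\in B$ be its upper tree edge, and let $aa'$ be a cycle edge of $B$. Since $y_B=0$, we have $2Y(B)=c(J(B,a))+c(J(B,a'))+c(aa')$, and hence
\begin{eqnarray}\label{eventb}
2Y&=&2\big(c(J_x)+c(f)+c(J(B,z))\big)\nonumber\\
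&&{}-c(J(B,a))-c(J(B,a'))-c(aa').
\end{eqnarray}
In (c), for the tight edge $e=xx'$,
\begin{equation}\label{eventc}
2Y=c(J_x)+c(J_{x'})+c(e).
\end{equation}
The right-hand sides are integer combinations of the weights. By linear independence, two of them can only be equal if they have the same coefficients.

We compare the coefficients modulo $2$. For an edge $f=xx'$ between top nodes $N\ni x$ and $N'\ni x'$, let $\lambda(f)\in(\Z/2\Z)^L$ be the incidence vector of the line edges in $\{f\}\cup J(N,x)\cup J(N',x')$. Extend $\lambda$ additively to sets of such edges. Then the coefficient vector in (\ref{eventc}) is congruent to $\lambda(C_e)$, where $C_e$ is the cycle of top nodes that $e$ forms with the tree.

\begin{claim}
At an event, the following hold.
\begin{itemize}
\item[(1)] A top node outside the tree has at most one tight edge to the outer nodes.
\item[(2)] At most one edge between outer nodes is tight.
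\item[(3)] If an inner blossom $B$ has value $0$, then no tight edge joins two outer nodes below $B$.
\end{itemize}
\end{claim}
\begin{proof}[Proof of claim.]
Let $Z$ be a set of edges between top nodes with $\lambda(Z)=0$. Then $Z$ consists of entry edges. If exactly two edges of $Z$ leave a top node, then they leave it at the same vertex, by Lemma~\ref{unique}. It follows that $Z$ does not consist of just two edges between the same two top nodes. Since the entry edges in $F$ are sealed, it also follows that
\begin{equation}\label{noF}
\text{no edge of $Z\cap F$ joins two top nodes that both have degree $2$ in $Z$.}
\end{equation}
Observe that the tree path between two distinct outer nodes contains an edge of $F$.

If two edges violate (1), they form a cycle $Z$ with the tree path between their outer ends, and $\lambda(Z)=0$ by (\ref{eventa}). This is impossible by the above.

If $e$ and $e'$ violate (2), then $Z:=C_e\sd C_{e'}$ satisfies $\lambda(Z)=0$ by (\ref{eventc}). If $Z$ is a single cycle, we get the same contradiction. Otherwise $C_e$ and $C_{e'}$ are edge-disjoint and share at most one node. Each of them contains an edge of $F$, and one of these two edges avoids the shared node. This contradicts (\ref{noF}).

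For (3), consider the set $J(B,a)\sd J(B,a')\sd\{aa'\}$. It has odd size and all its degrees are even. The entry edges form the cut between rows and columns, so the set contains an even number of entry edges, and hence an odd number of line edges. Therefore some line inside $B$ has an odd coefficient in (\ref{eventb}). If $e$ joins two outer nodes below $B$, then $C_e$ avoids $B$, and this line has an even coefficient in (\ref{eventc}). So $e$ is not tight.
\end{proof}

We now apply the first of the following cases that occurs. Throughout, $\epsilon>0$ is sufficiently small.

\textbf{Case 1:} Event (a) occurs at a top node $N$. Undo the last $\epsilon$ of the change of $y$. Then raise $y_N$ by $\epsilon$, and lower the value of its partner, if there is one, by $\epsilon$. By (1), exactly one new edge is tight, and all blossoms have positive value. If $N$ is exposed, the search ends. Otherwise we add $N$ and its partner to the tree and continue the round.

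\textbf{Case 2:} Event (b) occurs. Let $B$ be an inner blossom of value $0$ with no other such blossom below it. Undo the last $\epsilon$ of the change of $y$ on all tree nodes except $B$ and the nodes below it. Now $B$ is the only blossom of value $0$, and by (3) the tight edges between top nodes form a forest. Apply Lemma~\ref{perturb}, keeping $y_B=0$.

Let $z\in B$ be the end of the edge of $F$ at $B$. Remove $B$ from $\cB$, and add to $F$ the cycle edges of $B$ that lie in $J(B,z)$. Slightly lower the value of the child containing $z$, and raise that of its partner equally. This breaks the odd cycle, so that the tight edges between top nodes again form a forest. Lemmas~\ref{perturb} and \ref{seal} give a clean position, and the round ends. The number of blossoms has decreased, and $Y$ is arbitrarily close to its value at the event.

\textbf{Case 3:} Event (c) occurs, for a single edge $e$ by (2). Let $N_0$ be the node of $C_e$ nearest to the root. It is outer, and it is the only node of $C_e$ at which neither edge of $C_e$ is in $F$.

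If the two edges of $C_e$ at $N_0$ are not entry edges with a common end, let $H$ be the union of the nodes of $C_e$.

Otherwise these edges are entry edges $ra$ and $ra'$ with $r\in N_0$, where we may assume that $ra$ is a tree edge, so that $a$ lies in an inner node. Split $r$ along $\{a,a'\}$, creating $t$ and $b$, and add $bt$ to $F$. Let $H$ be the union of $\{t\}$ and the nodes of $C_e$ other than $N_0$. Finally, remove every entry edge $za$ with $z\notin H$, by subtracting a multiple of $t$ from $z$. Besides $za$, this affects only the pairs $za'$ and $zb$. Since $p(a)=p(a')=p(b)$, both have the same slack as $za$, which is positive. As in the proof of Lemma~\ref{seal}, no old blossom gets a new port and sealed edges stay sealed. Note that $a$ is not a port of $H$.

In both situations we add $H$ to $\cB$, with $y_H=0$. It satisfies (B1). Suppose that a path $Q$ violates (B2). At each end of an edge of $Q$, a second entry edge leaves the child concerned: either the next edge of $Q$, or an edge leaving $H$. So no edge of $Q$ was sealed, and $Q$ contains no edge of $F$. Hence $Q$ consists of the two cycle edges at $N_0$ in the first situation, and of $at$ and $ta'$ in the second. The former do not form a path of entry edges, and in the latter $a$ is not a port. So (B2) holds.

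Remove from $F$ the edges inside $H$. All remaining entry edges of $F$ are sealed, the edge $bt$ being sealed at $t$. The node $H$ is an outer node of the tree, attached to $N_0$ through the inner node $\{b\}$ in the second situation. No edge between top nodes outside the tree and $F$ is tight. So we can continue to change $y$ by a further $\epsilon$, which makes $y_H$ positive. Lemma~\ref{perturb} gives a clean position, and the round ends. Now $Y$ is strictly larger than it was at the event.

\medskip
It remains to see that a search is finite. Each round is finite, since the tree grows in Case 1. By (\ref{eventb}) and (\ref{eventc}), the value of $Y$ at the event that ends a round in Case 2 or 3 lies in the finite set
\begin{equation}
\Big\{\tfrac12\sum_{l\in L}m_lw_l \;\Big|\; m_l\in\Z,\ |m_l|\leq 6\Big\}.
\end{equation}
We keep the total perturbation at the end of each round smaller than the least gap in this set. Then these values of $Y$ never decrease from one round to the next, and they increase after Case 3. So Case 3 occurs finitely often. Since Case 2 removes a blossom, it also occurs finitely often.
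\end{proof}

From now on we fix the position given by Proposition~\ref{frame}. A \emph{state} is a matching of tight edges that covers all virtual vertices and has at most one edge leaving each node.

\begin{proposition}\label{extreme}
If $J$ is a state with at most $h$ holes, then $P(J)$ is $h$-extreme. More precisely, it is the heaviest matroid matching up to $X(J)\cap E$ of its size.
\end{proposition}
\begin{proof}
Let $J'$ be a matching that covers the same vertices as $J$. Its cost is the sum of the slacks of its edges, plus $\sum_B y_Bd_B(J')$, where $d_B(J')$ is the number of its edges leaving $B$. For singletons we have $d_B(J')=d_B(J)$. For blossoms these two numbers have the same parity, so that $d_B(J')\geq d_B(J)$. Since blossoms have positive value, $c(J')\geq c(J)$, with equality only if $J'$ is a state.

Suppose that $J'$ also has the same line edges as $J$. Then it has the same cost and is a state. By Lemma~\ref{unique}, it agrees with $J$ inside every top node. So $J\sd J'$ consists of tight edges between top nodes and has even degrees. As these edges form a forest, $J'=J$. By part (ii) of the Fact, $I(J)$ is a base of $M'$. Hence $P(J)$ is a matroid matching up to $X(J)\cap E$.

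Let $P$ be another one of the same size. Then $(E(P)\cup\{u,v\})\setminus X(J)$ is a base of $M'$. By part (i) of the Fact, $P=P(J')$ for a matching $J'$ covering the same vertices as $J$. Now $c(J')\geq c(J)$ means that $w(P)\leq w(P(J))$.
\end{proof}

\subsection*{Moving the holes}
Two states are \emph{adjacent} if their sets of line edges differ in at most one edge. They are \emph{joined with $s$ holes} if there is a sequence of states from one to the other, in which consecutive states are adjacent and every state has at most $s$ holes. The difficulty in joining states is that only real vertices can be holes.

Let $\mass{B}$ denote the number of real vertices in a node $B$, and call $B$ \emph{solid} if $\mass{B}>0$. Every blossom has $\mass{B}\geq2$, so the nodes that are not solid are virtual singletons. In every blossom we fix a child with the most real vertices, the \emph{heavy} child. As in the usual pebbling of trees, we will arrange that extra holes are kept waiting only while we work in a part that is smaller by a constant factor.

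Suppose that the edges of a state inside a node $B$ are those of $J(B,x)$. We say that $B$ is \emph{open at $x$} if $x$ is covered by an edge leaving $B$, and \emph{closed at $x$} if $x$ is a hole.

For a solid node $B$ and $x\in B$, we define a real vertex $\alpha(B,x)\in B$ recursively. If $B=\{x\}$, it is $x$. Otherwise, number the children $N_0,N_1,\ldots$ along the cycle, with $x\in N_0$, in a direction that gives the heavy child an even index. This is possible since the cycle is odd. Let $N_i$ be the first solid child of even index. Let $x_i:=x$ if $i=0$, and otherwise let $x_i\in N_i$ be the end of the cycle edge from $N_{i-1}$. We set
\begin{equation}\label{anchor}
\alpha(B,x):=\alpha(N_i,x_i).
\end{equation}

Let $B$ and $B'$ be disjoint solid nodes. A \emph{link} between them is a path $R$ of tight edges from some $x\in B$ to some $x'\in B'$, whose internal vertices are virtual and lie outside $B\cup B'$. A link contains at most one line edge. Two states \emph{differ by a reversal of $R$} if the following hold.
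\begin{itemize}
\item Apart from edges inside $B$ or inside $B'$, their symmetric difference is $R$.
\item In one of them $B$ is open at $x$, and in the other $B$ is closed at $\alpha(B,x)$.
\item In one of them $B'$ is open at $x'$, and in the other $B'$ is closed at $\alpha(B',x')$.
\end{itemize}
So a reversal creates two holes, removes two holes, or passes a hole from one node to the other.

\begin{lemma}\label{move}
Let $J$ and $J'$ be states, and let $q$ be the smaller of their numbers of holes.
\begin{itemize}
\item[(i)] If they differ by a reversal of a link between $B$ and $B'$, then they are joined with $q+5\log(\mass{B}+\mass{B'})$ holes.
\item[(ii)] If they differ only inside a node $B$ that is closed in both, then they are joined with $q+2+5\log\mass{B}$ holes.
\end{itemize}
\end{lemma}
\begin{proof}
We prove both parts together, by induction on the number of vertices of $B\cup B'$ in (i) and of $B$ in (ii).

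\medskip
(i) Let $R$ be the link, with ends $x\in B$ and $x'\in B'$, and let $m:=\mass{B}+\mass{B'}$. If both nodes are singletons, then $J$ and $J'$ are adjacent and have at most $q+2$ holes. So we may assume that $B$ is a blossom with $\mass{B}\geq\mass{B'}$, and that $B$ is open in $J$. Then $J$ has exactly $q$ holes, whether $B'$ is open or closed in $J$.

Take $N_0,N_1,\ldots$ and $N_i$ as in (\ref{anchor}). Between $N_0$ and $N_i$, the state $J$ uses the cycle edges $N_1N_2,\ldots,N_{i-1}N_i$, and $J'$ uses $N_0N_1,\ldots,N_{i-2}N_{i-1}$. On the rest of the cycle they agree. Let $S_1,\ldots,S_j$ be the solid children among $N_0,\ldots,N_{i-1}$, in this order. They have odd indices, so none of them is heavy.

If $j=0$, extend $R$ along the cycle to $N_i$ (there is nothing to extend if $i=0$). Then $J$ and $J'$ differ by a reversal of this link between $N_i$ and $B'$, and we are done by induction.

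If $j\geq1$, the cycle edges form links between $S_1$ and $S_2$, and so on, and between $S_j$ and $N_i$. Extending $R$ along the cycle gives a link between $B'$ and $S_1$. In $J$, each $S_g$ is open at the end of the link that follows it. We reverse the links from last to first.

The first reversal closes $S_j$ and $N_i$. By (ii), we then move the hole of $S_j$ to $\alpha(S_j,z)$, where $z$ is the end of the link preceding $S_j$. Reversing that link opens $S_j$ at $z$ and closes $S_{j-1}$. We continue in this way until the hole of $S_1$ has been moved. Up to this point only edges inside $B$ have changed, and each child has at most one edge leaving it, so all these matchings are states. Reversing the link between $B'$ and $S_1$ then gives $J'$.

We count the holes, using the induction hypothesis. The first reversal starts from $J$, and needs at most $q+5\log m$ holes. All later steps start from a state with $q+2$ holes. Since the $S_g$ are not heavy and $\mass{B}\geq\mass{B'}$, we have
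\begin{equation}
\mass{S_g}\leq \tfrac12 m,\qquad \mass{S_{g-1}}+\mass{S_g}\leq\tfrac23 m,\qquad \mass{S_1}+\mass{B'}\leq\tfrac34 m .
\end{equation}
So moving a hole needs at most $q+4+5\log\frac m2$ holes, and a later reversal needs at most $q+2+5\log\frac{3m}4$ holes. Both numbers are less than $q+5\log m$, because $5\log\frac43>2$.

\medskip
(ii) We may assume that $B$ is a blossom. If the holes of $J$ and $J'$ in $B$ lie in the same child, we are done by induction. So it suffices to join $J$ to a state that differs from it only inside $B$, and in which $B$ is closed at a vertex of the heavy child.

Number the children $N_0,N_1,\ldots$ along the cycle, so that $N_0$ contains the hole and the heavy child has an even index. Suppose that $N_0$ is not heavy. Let $N_i$ be the first solid child of positive even index, and let $S_1,\ldots,S_j$ be the solid children strictly between $N_0$ and $N_i$. Again these have odd indices and are not heavy. The cycle edges form links between consecutive members of $N_0,S_1,\ldots,S_j,N_i$.

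Move the hole of $N_0$ to $\alpha(N_0,z)$, where $z$ is the end of the first link. Then reverse the links from last to first, moving the hole in each $S_g$ between the two reversals at $S_g$, exactly as in (i). In the resulting state, $B$ is closed at a vertex of $N_i$. We repeat this from $N_i$, in the same direction, until we arrive at the heavy child.

Each step starts from a state with at most $q+2$ holes. By induction, a reversal needs at most $q+2+5\log\mass{B}$ holes. Moving a hole inside a child that is not heavy needs at most $q+4+5\log(\frac12\mass{B})$ holes, which is less.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{connect}]
Let $N_0,N_1,\ldots,N_d$ be the alternating path of top nodes from Proposition~\ref{frame}, where $u\in N_0$, $N_d=\{v\}$ and $d$ is odd. Completing $F$ inside the top nodes, with $J(N_0,u)$ in $N_0$, gives a state $J$ with holes $u$ and $v$. Augmenting $F$ along the path and completing it gives a state $J'$ without holes. Since $|I(J)|=|I(J')|=2k+2$, Proposition~\ref{extreme} shows that $P(J)$ and $P(J')$ are the heaviest matroid matchings of sizes $k+1$ and $k$.

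Starting from $J$, move the hole of $N_0$ along the path, from each solid node of even index to the next, as in the proof of Lemma~\ref{move}(ii). Let $N_i$ be the last solid node of even index. The solid nodes after it have odd indices, and the last of them is the closed node $\{v\}$. Reverse the links between these nodes from last to first, back to $N_i$, moving the holes inside the nodes as before. This passes the hole at $v$ backwards, and the final reversal removes both holes. The result is $J'$.

Each step starts from a state with at most $4$ holes, and there are $2n+2$ real vertices. By Lemma~\ref{move}, $J$ and $J'$ are joined with $6+5\log(2n+2)$ holes, and hence with $h$ holes. By Proposition~\ref{extreme}, the corresponding sets of lines are $h$-extreme. This completes the proof.
\end{proof}

\section{Locally representable matroids}
Since the algorithm never sees the representation, one might hope that it is enough to exclude a few small non-representable minors, such as the V\'amos matroid. We show that this is not so. The construction hides one base, as in \cite{JensenKorte,Lovasz}. The idea of placing a matroid between two representable ones that differ in a few distant bases is also used in \cite{MNW}.

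\begin{theorem}\label{local}
Let $\ell\geq2$, $m\geq1$ and $n=2\ell m$. Every deterministic algorithm that finds a maximum size matroid matching on $n$ lines needs at least $2^m$ oracle calls, even if all minors of $M$ with fewer than $4\ell$ elements are representable over $\Q$.
\end{theorem}
\begin{proof}
Let $U$ and $V$ be rational vector spaces, and let $a_l\in U$ and $b_l\in V$ be given for $l\in L$. Choose generic vectors $g_l\in U$, and place the two elements of $l$ generically in the span of $a_l$ and $b_l+g_l$ in $U\oplus V$.

For $P\subseteq L$, let $r_a(P)$ and $r_b(P)$ be the ranks of $\{a_l\mid l\in P\}$ and $\{b_l\mid l\in P\}$. The dependencies among the $b_l$ contribute $|P|-r_b(P)$ generic vectors of $U$. So $E(P)$ has rank
\begin{equation}\label{rankformula}
f(P)=\min\{r_a(P)+|P|,\ \dim U+r_b(P)\}.
\end{equation}
By Rado's theorem, a set $I\subseteq E$ is independent if and only if
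\begin{equation}\label{rado}
|I\cap E(P)|\leq f(P)\quad\text{for all $P\subseteq L$.}
\end{equation}
More generally, (\ref{rado}) defines a matroid for every integer-valued, nondecreasing, submodular function $f$ with $f(\emptyset)=0$ (see \cite{Oxley}).

Identify $L$ with the edge set of the disjoint union of $m$ cycles of length $2\ell$. This is a bipartite graph with two colour classes of size $r:=\ell m$. Number each class $1,\ldots,r$, and let $\sigma(l)$ and $\tau(l)$ be the two ends of $l$. The graph has $2^m$ perfect matchings, and any two of them differ in at least $2\ell$ edges. We make two choices of vectors, in which the $e_i$ are unit vectors.
\begin{itemize}
\item For $M_1$, let $U=V=\Q^r$, $a_l=e_{\sigma(l)}$ and $b_l=e_{\tau(l)}$.
\item For $M_0$, let $U=\Q^r/\langle e_1+\cdots+e_r\rangle$ and $a_l=e_{\sigma(l)}$. Let $V=\Q^{r+1}$, and let the two edges with $\tau(l)=i$ have $b_l=e_i$ and $b_l=e_i+e_{r+1}$.
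\end{itemize}

Let $f_1$ and $f_0$ be the corresponding functions (\ref{rankformula}). If $\tau$ is not injective on $P$, then both $f_0(P)$ and $f_1(P)$ equal $\min\{|\sigma(P)|+|P|,\ r+|\tau(P)|\}$. If $\tau$ is injective on $P$, then
\begin{equation}
f_1(P)=|P|+|\sigma(P)|,\qquad f_0(P)=|P|+\min\{|\sigma(P)|,r-1\}.
\end{equation}
So $f_0$ and $f_1$ differ exactly on the perfect matchings, where they take the values $2r-1$ and $2r$. Both matroids have rank $2r$. The independent sets of $M_1$ are those of $M_0$ together with the sets $E(Q)$, for $Q$ a perfect matching. Moreover, $M_0$ has no matroid matching of size $r$.

For a perfect matching $Q$, let $f_Q$ agree with $f_0$, except that $f_Q(Q)=2r$. Monotonicity and submodularity can be checked on families of sets that pairwise differ in at most two lines. On such a family, $f_Q$ agrees with $f_0$ or with $f_1$. So $f_Q$ defines a matroid $M_Q$, whose independent sets are those of $M_0$ together with $E(Q)$.

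Consider a minor of $M_Q$ on a set $S$ with $|S|<4\ell$. For a suitable $C\subseteq E\setminus S$, its bases are the sets $I\subseteq S$ for which $I\cup C$ is a base of $M_Q$. At most one of the sets $I\cup C$ is of the form $E(Q')$ with $Q'$ a perfect matching. So the minor is also a minor of $M_0$ or of $M_1$, and it is representable over $\Q$.

Finally, an algorithm running on $M_0$ must query $E(Q)$ for every perfect matching $Q$. Otherwise it gives the same answer on $M_Q$, which has a matroid matching of size $r$.
\end{proof}

\end{document}
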